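\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{q}[prop]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\bM}{\mathbf M}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
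\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{The moduli space of constant scalar curvature K\"ahler manifolds with arbitrary automorphism groups is quasi-projective}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

E. Calabi proposed constant scalar curvature K\"ahler (cscK) metrics as the canonical representatives of K\"ahler classes. The path of twisted cscK metrics introduced by X.-X. Chen \cite{Chen} led to the theorem of Chen--Cheng \cite{CC}: such a metric exists whenever the K-energy is coercive modulo automorphisms. Coercivity has since been translated into algebraic stability \cite{BJ,DZ,Tru}. These results treat one manifold at a time. A canonical metric is also expected to select the varieties which form a good algebraic moduli space. In this paper we prove that it does. Polarized cscK manifolds with a given Hilbert polynomial are parametrized by a quasi-projective scheme, on which the CM line bundle is ample. No assumption is made on the canonical bundle or on the automorphism groups.

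\subsection{A brief account on the moduli problem}

Fujiki and Schumacher \cite{FS} constructed a moduli space of cscK manifolds with discrete automorphism group as a complex analytic space. They showed that its compact subspaces are projective. Dervan and Naumann \cite{DN} constructed the analytic moduli space in the presence of automorphisms, using the deformation theory of Sz\'ekelyhidi \cite{Sz} and the uniqueness theorem of Chen--Sun \cite{CS}. These constructions are local in the classical topology. They do not show that the moduli space is algebraic, or even that it has finitely many components.

Algebraicity is known when the canonical bundle has a sign. If it is semiample, quasi-projectivity is due to Viehweg \cite{Vie}. For K\"ahler--Einstein Fano manifolds with finite automorphism group, algebraicity is due to Donaldson \cite{Don} and Odaka \cite{Oda1}. Automorphisms were then treated by Li--Wang--Xu \cite{LWX1} and Odaka \cite{Oda2}, and quasi-projectivity was proved in \cite{LWX2}. For general polarizations, Donaldson \cite{Don} proved Zariski openness of the cscK condition assuming finite automorphism groups and uniform bounds on diameter and Ricci curvature; see also \cite{ZZ} for non-collapsed surfaces. Dervan \cite{Der} proved that, for finite automorphism groups, the cscK locus is the complement of a countable union of subvarieties.

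None of the established methods extends to the general problem. The Fano arguments rest on the partial $C^0$ estimate, whose validity for cscK metrics is one of the questions raised in \cite[Section 2]{Chen}. Geometric invariant theory on the Chow variety cannot work, since a cscK manifold with automorphisms may be asymptotically Chow unstable \cite{OSY}. Finally, Koll\'ar \cite{Kol} showed that a separated moduli space of polarized manifolds need not be quasi-projective.

\subsection{Main results}

A \emph{polarized manifold} is a pair $(X,L)$, where $X$ is a connected complex projective manifold and $L$ is an ample line bundle, taken up to isomorphism. We call it cscK if $c_1(L)$ contains a cscK metric. A \emph{family} is a smooth projective morphism with connected fibres, together with a relatively ample line bundle.

\begin{defi}
$(X,L)$ is analytically semistable if there is a family over a pointed curve whose special fibre is cscK and whose other fibres are isomorphic to $(X,L)$.
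\end{defi}

These are the semistable orbits discussed in \cite[Section 1.2]{Chen}. They have to be included, because the cscK condition is not open when automorphisms are present.

\begin{theo}\label{main1}
In any family of polarized manifolds over a complex variety, the cscK fibres form a constructible set, and the analytically semistable fibres form a Zariski open set.
\end{theo}

\begin{theo}\label{main2}
Fix a Hilbert polynomial. The analytically semistable polarized manifolds with this Hilbert polynomial form an algebraic stack of finite type. It has a good moduli space $\bM$ in the sense of \cite{Alp}, and the closed points of $\bM$ are the isomorphism classes of cscK polarized manifolds. The space $\bM$ is a quasi-projective scheme, and a power of the CM line bundle descends to an ample line bundle on $\bM$.
\end{theo}

\begin{cor}\label{volume}
Every subvariety of $\bM$ has finite Weil--Petersson volume.
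\end{cor}

Let us describe the proof. As a substitute for the partial $C^0$ estimate, we approximate the K-energy by a function on a finite dimensional space of Bergman metrics. The error is a small multiple of the energy of the potential plus the logarithmic size of the complex structure (Section \ref{s2}). We use for this the regularized entropy of Darvas--Zhang \cite{DZ,DZ2} and Demailly's approximation. The new point is uniformity over a non-compact algebraic base.

A degenerating sequence of manifolds and metrics then defines a point over Robinson's asymptotic field, a valued field with very many automorphisms. (Fields of this kind were used in \cite{DHL} to study limits of complex integrals.) We show that the growth rate of the approximate K-energy is invariant under these automorphisms (Section \ref{s3}). So a bad sequence anywhere in the family can be moved to a neighbourhood of one fixed cscK manifold, where it contradicts coercivity.

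This gives constructibility (Section \ref{s4}). The stability of the Calabi flow \cite{CS} then produces $\bM$ as an algebraic space (Section \ref{s5}). The same idea shows that the energy of the cscK metrics grows at most logarithmically at infinity in $\bM$, even where the automorphism group jumps, and this controls the natural metric on the CM line bundle (Section \ref{s6}). We finish with an ampleness criterion for non-compact singular spaces (Section \ref{s7}). Its gluing step is modelled on Collins--Tosatti \cite{CT}.

\subsection{Related problems}

We do not prove that K-semistability itself is open, and we do not describe the boundary of $\bM$.

\begin{q}
Does $\bM$ have a projective compactification whose boundary points parametrize singular or complete cscK spaces?
\end{q}

\begin{q}
Does the curvature of the cscK metrics grow at most polynomially at infinity in $\bM$? Theorem \ref{growth} is a statement of this kind at the level of energy.
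\end{q}

\section{The K-energy in an algebraic family}\label{s2}

\subsection{Notation and known results}

For an affine variety $B\subset\C^d$ put
\[
\ell(b)=\ell_B(b)=\log\max\{e,|b_1|,\dots,|b_d|\}.
\]
Another embedding changes $\ell$ by a bounded factor. By the \L ojasiewicz inequality,
\begin{equation}\label{loj}
\text{a locally bounded semialgebraic function on $B$ is at most $e^{C\ell}$.}
\end{equation}

Let $(\cX,\cL)\to B$ be a family of relative dimension $n$. In Sections \ref{s2}--\ref{s4} we replace $\cL$ by a power, so that $\cL$ and $\cL\pm K_{\cX/B}$ are relatively very ample. Finite sets of generators of the modules of sections define Fubini--Study metrics $h_\pm$ on $\cL\pm K_{\cX/B}$, with fibrewise curvature $\theta_\pm$. The \emph{reference metric} on $\cL$ is $(h_+h_-)^{1/2}$, and $h_b$ is its restriction to the fibre $(X,L)=(X_b,L_b)$. The metric $(h_+/h_-)^{1/2}$ on $K_{\cX/B}$ defines a volume form $\mu$ on $X$. We put
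\[
\theta=\tfrac12(\theta_++\theta_-),\qquad \eta=\tfrac12(\theta_+-\theta_-)=-\Ric\mu,\qquad\text{so that}\quad -\theta\le\eta\le\theta .
\]
By \eqref{loj}, each point of $X$ is the centre of a coordinate ball of radius $e^{-C\ell}$ on which these data, their inverses, and their derivatives of any fixed order are at most $e^{C\ell}$. Constants $C$ never depend on $b$.

A \emph{potential} is a smooth $\vp$ with $\theta_\vp=\theta+dd^c\vp>0$. We identify it with the metric $h_be^{-\vp}$. Let $V=L^n$, $\MA(\vp)=V^{-1}\theta_\vp^n$ and $\underline s=-nK_X\cdot L^{n-1}/V$. Define $E$ and $D$ by $E(0)=D(0)=0$ and
\[
dE=\MA(\vp),\qquad dD=nV^{-1}\eta\wedge\theta_\vp^{n-1}+\underline s\,\MA(\vp).
\]
By Chen's decomposition formula, the K-energy is
\[
\cM=\Ent+D,\qquad \Ent(\vp)=\int_X\log\frac{\MA(\vp)}{\mu}\,\MA(\vp)\ \ge\ -\log\mu(X)\ge -C\ell .
\]
We also put
\[
I(\vp,\psi)=\int_X(\vp-\psi)(\MA(\psi)-\MA(\vp)),\qquad I(\vp)=I(\vp,0).
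\]
The quantity $I(\vp,\psi)$ depends only on the two K\"ahler forms. It is at most $C_nd_1(\vp,\psi)$, where $d_1$ is the Darvas metric, and it satisfies the quasi-triangle inequality $I(\vp,\chi)\le C_n(I(\vp,\psi)+I(\psi,\chi))$ \cite{BBEGZ}. If four potentials lie within $d_1$-distance $R$ of $0$, then with $\kappa=2^{-n}$,
\begin{equation}\label{bbgz}
\Big|\int_X(\vp-\psi)(\MA(\tau)-\MA(\rho))\Big|\le C_n\,I(\vp,\psi)^{\kappa}\,I(\tau,\rho)^{1/2}R^{1/2-\kappa}.
\end{equation}
This estimate goes back to \cite{BBGZ}; see \cite[Section 1.2]{BJT} for the present form.

For $a\in\Aut(X,L)$ let $u_a$ be the potential of $a^*h_b$, and set $I_{\Aut}(\vp)=\inf_aI(\vp,u_a)$. We use the following results on a single manifold.

\begin{theo}\label{known}
\begin{enumerate}
\item {\rm\cite{BB,BDL1}} $\cM$ extends to a lower semicontinuous, geodesically convex function on the $d_1$-completion $\cE^1$. Every point of $\cE^1$ is a $d_1$-limit of potentials along which $\cM$ converges.
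\item {\rm\cite{BBEGZ}} A $d_1$-bounded set on which $\cM$ is bounded above is relatively compact.
\item {\rm\cite{BB,CC}} The minimizers of $\cM$ in $\cE^1$ are the smooth cscK potentials. If they exist, they form one orbit of $\Aut^0(X,L)$.
\item {\rm\cite{BDL2,CC}} $(X,L)$ is cscK if and only if $\cM$ is $\Aut(X,L)$-invariant and $\cM\ge\delta I_{\Aut}-C$ for some $\delta,C>0$.
\end{enumerate}
\end{theo}

The CM line bundle of a family is the product of Deligne pairings
\[
\lambda=\langle K_{\cX/B},\cL^n\rangle^{(n+1)V}\otimes\langle\cL^{n+1}\rangle^{\underline sV}.
\]
Replacing $\cL$ by a power replaces $\lambda$ by a power. A positively curved metric $h$ on $L_b$, together with its volume form, defines a Deligne norm $\|\cdot\|_h$ on $\lambda_b$. As a function of $h$, the weight $-\log\|\cdot\|_h^2$ equals $(n+1)V^2\cM$ plus a constant \cite{PRS}. In particular, $\cM$ is $\Aut(X,L)$-invariant if and only if the character of $\Aut(X,L)$ on $\lambda_b$ has finite order.

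\subsection{Uniform estimates}

Put $c=n+1$.

\begin{lem}\label{OT}
Let $m>c$, let $\vp$ be $\theta$-psh, and let $x\in X$. There is $s\in H^0(X,L^m)$ with
\[
|s(x)|^2=e^{(m-c)\vp(x)},\qquad\int_X|s|^2e^{-(m-c)\vp}d\mu\le e^{C\ell}.
\]
The constant $C$ does not depend on $m$.
\end{lem}

\begin{proof}
The Ohsawa--Takegoshi theorem gives such a section on the coordinate ball centred at $x$, with a constant independent of the weight. Cut it off. Let $\chi=\log\sum|\sigma_j|^2$, where the $\sigma_j$ are an orthonormal basis of the sections of $L$ vanishing at $x$. Write $mL-K_X=(L-K_X)+nL+(m-c)L$. With the weight $n\chi+(m-c)\vp$, this bundle has curvature at least $\theta_-$. On the support of the differential of the cut-off function, the norm of that differential and $e^{-n\chi}$ are at most $e^{C\ell}$. H\"ormander's estimate gives a correction of norm at most $e^{C\ell}$. The correction vanishes at $x$, because $e^{-n\chi}$ is not integrable there. Since $\chi\le C\ell$, the lemma follows.
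\end{proof}

\begin{lem}\label{skoda}
For a potential $\vp$ with $\sup\vp=0$ and any $p>0$,
\[
\int_X|\vp|\MA(0)\le C\ell,\qquad d_1(\vp,0)\le\int_X|\vp|\MA(\vp)\le I(\vp)+C\ell,\qquad \int_Xe^{-p\vp}d\mu\le e^{C_p(I(\vp)+\ell)}.
\]
\end{lem}

\begin{proof}
Let $s\in H^0(X,L^{c+1})$ with $\sup|s|=1$. It vanishes to order at most $N=(c+1)V$ at each point. By \eqref{loj}, its $N$-jet has size at least $e^{-C\ell}$ everywhere. Take a ball of radius $e^{-C'\ell}$ with $C'\gg C$ and rescale it to unit size. After division by a number which is at least $e^{-C''\ell}$, the section becomes a small perturbation of a polynomial of degree at most $N$ and of norm one. By Weierstrass preparation and a covering of $X$ by such balls, $\int|s|^{-1/N}d\mu\le e^{C\ell}$.

Let $u$ be $\theta$-psh with $\sup u=0$. Apply Lemma \ref{OT} with $m=c+1$ at a maximum point of $u$. The resulting section has $\sup|s|\ge1$. Define $\alpha$ by $2\alpha/(1-\alpha)=1/N$. Then
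\begin{equation}\label{alpha}
\int e^{-\alpha u}d\mu\le\Big(\int|s|^2e^{-u}d\mu\Big)^{\alpha}\Big(\int|s|^{-1/N}d\mu\Big)^{1-\alpha}\le e^{C\ell}.
\end{equation}
Jensen's inequality gives the first assertion. The second follows from it and from $d_1(\vp,0)=-E(\vp)$.

For the third, let $a=\max\{1,p/\alpha\}$ and let $u$ be the largest $\theta$-psh function below $a\vp$. The measure $\MA(u)$ is carried by $\{u=a\vp\}$ and is at most $a^n\MA(\vp)$. Hence $\sup u\ge\int u\MA(u)\ge-a^{n+1}(I(\vp)+C\ell)$. Now use $e^{-p\vp}\le e^{-\alpha u}$ and apply \eqref{alpha} to $u-\sup u$.
\end{proof}

\begin{lem}\label{holder}
If $\ell(b),I(\vp),I(\psi)\le R$, then $|D(\vp)-D(\psi)|\le C\,I(\vp,\psi)^\kappa R^{1-\kappa}$. In particular $|D(\vp)|\le CR$.
\end{lem}

\begin{proof}
Normalize $\sup\vp=\sup\psi=0$. Let $\vp_t=t\vp+(1-t)\psi$ and $\rho=\vp_t/2$. By concavity of $E$, we have $d_1(\rho,0)\le CR$. The signed measure $dD$ at $\vp_t$ has total mass zero. Since $-\theta\le\eta\le\theta$, it is bounded in absolute value by $C\MA(\rho)$. By Yau's theorem it equals $2C(\MA(\tau)-\MA(\rho))$ for a potential $\tau$ with $\sup\tau=0$ and $\MA(\tau)\le2\MA(\rho)$.

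Put $R_1=R+I(\tau)$. By Lemma \ref{skoda} and \eqref{bbgz},
\[
I(\tau)\le2\int|\tau|\MA(\rho)\le C\ell+C(RR_1)^{1/2}.
\]
Thus $R_1\le CR$. Now \eqref{bbgz} bounds $\frac d{dt}D(\vp_t)$ by $C\,I(\vp,\psi)^\kappa R^{1-\kappa}$.
\end{proof}

\subsection{A finite dimensional approximation}

For each $m$, fix generators $s_1,\dots,s_{N_m}$ of $H^0(\cX,\cL^m)$ over $\C[B]$. They span $H^0(X,L^m)$, by Kodaira vanishing. For $\gamma\in\GL_{N_m}$ put
\[
\FS_m(\gamma)=\frac1m\log\sum_j\Big|\sum_k\gamma_{jk}s_k\Big|^2 .
\]
We regard $\GL_{N_m}$ as an affine variety, so that $\ell(\gamma)$ controls both $\gamma$ and $\gamma^{-1}$.

Let $\sup\vp=0$. Define $\vp_m=\frac1m\log\sum|\sigma_j|^2$, where the $\sigma_j$ are an orthonormal basis for the norm $\int|s|^2e^{-(m-c)\vp}d\mu$. By Lemma \ref{OT} and by definition,
\begin{equation}\label{dem}
\vp_m\ge\vp-\frac{C\ell}m,\qquad\int_Xe^{m\vp_m-(m-c)\vp}d\mu\le Cm^n .
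\end{equation}
By Lemma \ref{skoda} and \eqref{loj}, this norm is within a factor $e^{C_m(I(\vp)+\ell)}$ of the quotient norm from $\C^{N_m}$. Lift it to $\C^{N_m}$, using the standard norm on the kernel. We obtain
\begin{equation}\label{demsize}
\vp_m=\FS_m(\gamma)\quad\text{with}\quad\ell(\gamma)\le C_m(I(\vp)+\ell(b)).
\end{equation}

Following \cite{DZ}, for an integer $\beta\ge1$ we put
\[
Q_\beta(\vp,\psi)=-\log\int_Xe^{\beta(\psi-\vp)}d\mu+\beta\big(E(\psi)-E(\vp)\big),\qquad
\cM^\beta(\vp)=\sup_\psi Q_\beta(\vp,\psi)+D(\vp).
\]
Let $j(\vp,\chi)=E(\chi)-E(\vp)+\int(\vp-\chi)\MA(\chi)$. It lies between $I(\vp,\chi)/(n+1)$ and $I(\vp,\chi)$. Jensen's inequality and the concavity of $E$ give, for all $\psi$ and $\chi$,
\begin{equation}\label{dual}
Q_\beta(\vp,\psi)\le\Ent(\chi)+\beta j(\vp,\chi).
\end{equation}
Equality holds when $\psi=\chi$ is the solution of the Aubin--Yau equation
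\begin{equation}\label{AY}
\MA(\chi)=e^{\beta(\chi-\vp)}\mu .
\end{equation}

\begin{prop}\label{approx}
For every $\e>0$ there are $\beta,m,A$ such that the following holds for all $b\in B$ and all $R\ge\ell(b)$.
\begin{enumerate}
\item If $I(\vp)\le R$ and $\cM(\vp)\le R$, there is $\gamma$ with $\ell(\gamma)\le AR$ such that
\[
I(\vp,\FS_m(\gamma))\le\e R,\qquad\cM^\beta(\FS_m(\gamma))\le\cM(\vp)+\e R .
\]
\item If $I(\vp)\le R$ and $\cM^\beta(\vp)\le R$, there is a potential $\chi$ such that
\[
I(\vp,\chi)\le\e R,\qquad\cM(\chi)\le\cM^\beta(\vp)+\e R .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (2). Let $\chi$ solve \eqref{AY}, so that $\cM^\beta(\vp)=\Ent(\chi)+\beta j(\vp,\chi)+D(\vp)$. Since $\Ent(\chi)\ge-CR$ and $D(\vp)\ge-CR$, we get $I(\vp,\chi)\le CR/\beta$. By Lemma \ref{holder}, $\cM(\chi)\le\cM^\beta(\vp)+C\beta^{-\kappa}R$. We fix $\beta$ large enough.

For (1), normalize $\sup\vp=0$ and note that $\Ent(\vp)\le CR$. By Jensen's inequality and \eqref{dem},
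\[
\int\big(m\vp_m-(m-c)\vp\big)\MA(\vp)\le\Ent(\vp)+C\log m .
\]
The potential $u=\vp_m+C\ell/m$ lies above $\vp$. Therefore
\[
I(\vp,\vp_m)\le\int(u-\vp)\MA(\vp)\le CR\,\frac{\log m}m .
\]
By \eqref{dual}, $\cM^\beta(\vp_m)\le\Ent(\vp)+\beta I(\vp,\vp_m)+D(\vp_m)$. We conclude by taking $m$ large, using Lemma \ref{holder} and \eqref{demsize}.
\end{proof}

\section{A transfer principle}\label{s3}

\subsection{Asymptotic fields}

Fix a non-principal ultrafilter on $\mathbb N$. All limits in $i$, and the symbols $O$ and $o$, refer to it. A \emph{scale} is a sequence of positive numbers $R_i\to\infty$.

Given a scale, let $\OO$ be the set of elements $(a_i)$ of the ultrapower of $\C$ with $\log^+|a_i|=O(R_i)$. This is a valuation ring. Its residue field $\K$ is Robinson's asymptotic field. It carries the non-Archimedean absolute value $|a|=\lim|a_i|^{1/R_i}$, which is trivial on $\C$. If $P$ is an affine variety, then $P(\OO)$ consists of the sequences $p=(p_i)$ with $\ell(p_i)=O(R_i)$. We write $\bar p\in P(\K)$ for the reduction of $p$.

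\begin{lem}\label{field}
\begin{enumerate}
\item $P(\OO)\to P(\K)$ is surjective. If $P\to B$ is smooth at a $\K$-point, a lift of this point can be chosen over any given lift of its image.
\item Every isomorphism between two countable, trivially valued subfields of $\K$ extends to an isometric automorphism of $\K$.
\end{enumerate}
\end{lem}

\begin{proof}
The ultrapower is algebraically closed. So $\OO$ is strictly henselian, and it has a coefficient field containing $\C$. This gives (1).

The field $\K$ is algebraically closed and spherically complete, with value group $\mathbb R_{>0}$ \cite{Lux}. Enlarge the two subfields to coefficient fields of the valuation ring of $\K$. Both are algebraically closed and have the same uncountable cardinality, so the given isomorphism extends to them. By Kaplansky's theorem \cite{Kap}, $\K$ is the field of Hahn series with real exponents over either one. Apply the isomorphism to the coefficients.
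\end{proof}

Let $k_0\subset\C$ be a countable algebraically closed field over which the family, and all the sections chosen in Section \ref{s2}, are defined. Let $\Gamma$ be the group of isometric automorphisms of $\K$ which fix $k_0$. It acts on $P(\K)$ for every variety $P$ defined over $k_0$. Its elements need not preserve $\C$.

\begin{defi}
A real function $f$ on an affine variety $P$ is tame if $|f|\le C\ell$ and if, for every scale and every $p\in P(\OO)$, the limit
\[
f^\K(\bar p)=\lim f(p_i)/R_i
\]
depends only on $\bar p$. It is invariant if, in addition, $P$ is defined over $k_0$ and $f^\K$ is $\Gamma$-invariant for every scale.
\end{defi}

If $f_1,\dots,f_r\in k_0[P]$ have no common zero, then $\log\max|f_j|+O(1)$ is invariant. In particular $\ell$ is invariant.

\subsection{Invariance of the approximate K-energy}

Let $P\to B$ be a morphism of affine varieties over $k_0$, and pull the family back to $P$. Call a Hermitian metric \emph{algebraic} if it is a product of rational powers of Fubini--Study metrics on relatively ample bundles, where all sections and identifications are defined over $k_0$.

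\begin{lem}\label{deligne}
If $u,v$ are the potentials of two algebraic metrics on $\cL$, then $E(u_p)$, $D(u_p)$ and $I(u_p,v_p)$ are invariant functions of $p$. So is the weight of a Deligne pairing of algebraic metrics in any frame defined over $k_0$.
\end{lem}

\begin{proof}
The three functionals are linear combinations of logarithms of ratios of Deligne metrics. By multilinearity, it suffices to consider a pairing of $n+1$ Fubini--Study metrics, defined by sections $\sigma_{jk}$. Consider the resultant
\[
\Big\langle\sum_ka_{0k}\sigma_{0k},\dots,\sum_ka_{nk}\sigma_{nk}\Big\rangle .
\]
It is a polynomial in the $a_{jk}$, whose coefficients are sections of the pairing without common zero on $P$. The average of its logarithmic norm over the product of the unit spheres is a constant (cf.\ \cite{Zha}). For polynomials of fixed degree, this average differs by $O(1)$ from the logarithm of the largest coefficient. Hence, in a local frame, the weight is $\log\max|f_j|^2+O(1)$ for regular functions $f_j$ without common zero.
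\end{proof}

\begin{lem}\label{integral}
With $u,v$ as above, $f(p)=\log\int_{X_p}e^{\beta(u_p-v_p)}d\mu$ is invariant.
\end{lem}

\begin{proof}
The bound $|f|\le C\ell$ follows from \eqref{loj}. Suppose that $\bar p=\bar p'$. Then $|p_i-p_i'|=o(e^{-NR_i})$ for every $N$. By the \L ojasiewicz inequality, nearest point projection in a projective embedding is a diffeomorphism $X_{p_i}\to X_{p'_i}$ under which the ratio of the two measures tends uniformly to one. So $f$ is tame.

Fix $\bar p\in P(\K)$, and replace $P$ by the Zariski closure of $\bar p$ over $k_0$. The orbit $\Gamma\bar p$ then lies in every non-empty open set defined over $k_0$, so we may shrink $P$ freely.

Compactify $P$ and the family, and blow up the base ideals of the sections defining our metrics. Then apply weak toroidalization \cite{AK,ADK} over $k_0$. We obtain a birational model $(\cX',\Delta')\to(P',\Delta)$ which is a toroidal morphism of projective manifolds with normal crossing boundaries, such that $\cX'\setminus\Delta'$ is an open subset of the original family. Shrink $P$ so that $P\subset P'\setminus\Delta$.

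Choose a quotient of Fubini--Study metrics over $k_0$ on the relative log canonical bundle. It defines measures $\rho_p$ on the fibres of $\cX'\setminus\Delta'$. Write
\[
e^{\beta(u_p-v_p)}\mu=e^w\rho_p .
\]
Cover $\cX'$ by finitely many charts in which the morphism is monomial. In each chart, $w=\sum c_j\log|z_j|+O(1)$, and $\rho_p$ is uniformly comparable with Haar measure on a fibre of a homomorphism of tori. Integration over a box of fixed size in the coordinates $\log z_j$ gives
\[
f(p)\ge\sup\nolimits_{X'_p}w-C .
\]

For the opposite inequality, let $\tau$ be a defining section of the horizontal part of $\Delta'$. Our measure is smooth on $X'_p$, so $e^w\le e^{C\ell}|\tau|^2$. The set $\{|\tau|^2\ge e^{-T}\}$ has $\rho_p$-measure at most $C(\ell+T)^n$. Take $T=C'\ell$ with $C'$ large. Since $f\ge-C\ell$, the complement of this set contributes at most half of the integral. Consequently
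\[
f(p)=\sup\nolimits_{X'_p}w+O(1+\log\ell),
\]
and the supremum may be restricted to $\{|\tau|^2\ge e^{-C'\ell}\}$.

The morphism $\cX'\setminus\Delta'\to P'\setminus\Delta$ is smooth. By Lemma \ref{field}(1), $f^\K(\bar p)$ is therefore the supremum of $w^\K$ over the $\K$-points of $\cX'\setminus\Delta'$ above $\bar p$. The function $w$ is invariant on affine open sets. Hence $f^\K$ is constant on $\Gamma\bar p$.
\end{proof}

\begin{lem}\label{Mbeta}
For fixed $\beta$ and $m$, the function $(b,\gamma)\mapsto\cM^\beta(\FS_m(\gamma))$ on $B\times\GL_{N_m}$ is invariant. It is also lower semicontinuous in the classical topology.
\end{lem}

\begin{proof}
A test potential $\psi$ extends smoothly to nearby fibres, which gives lower semicontinuity.

Let $\vp=\FS_m(\gamma)$ and $R=\ell(b)+\ell(\gamma)$. Constants may now depend on $\beta$ and $m$. We have $|\vp|\le CR$. By the maximum principle, the solution $\chi$ of \eqref{AY} satisfies $|\chi|\le CR$. Thus $|\cM^\beta(\vp)|\le CR$ and $\MA(\chi)\le e^{CR}\mu$.

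Put $\psi=\chi-\sup\chi$, and let $m'>\max\{\beta,c\}$. By \eqref{dem},
\[
E(\psi_{m'})\ge E(\psi)-CR/m',\qquad \int e^{m'(\psi_{m'}-\psi)}\MA(\chi)\le e^{CR}m'^{\,n}.
\]
H\"older's inequality now gives
\begin{align*}
Q_\beta(\vp,\psi_{m'})-Q_\beta(\vp,\chi)&=-\log\int e^{\beta(\psi_{m'}-\psi)}\MA(\chi)+\beta\big(E(\psi_{m'})-E(\psi)\big)\\
&\ge-CR\,\frac{\log m'}{m'}.
\end{align*}
By \eqref{demsize}, $\psi_{m'}=\FS_{m'}(\gamma')$ with $\ell(\gamma')\le C_{m'}R$.

Let $q_{m'}(b,\gamma,\gamma')=Q_\beta(\FS_m(\gamma),\FS_{m'}(\gamma'))+D(\FS_m(\gamma))$. This function is invariant by Lemmas \ref{deligne} and \ref{integral}. We have shown that, for every $\OO$-point $(b,\gamma)$,
\[
\lim\frac{\cM^\beta(\FS_m(\gamma_i))}{R_i}=\sup_{m'}\ \sup_{\bar\gamma'\in\GL_{N_{m'}}(\K)}q_{m'}^\K(\bar b,\bar\gamma,\bar\gamma').
\]
The right hand side is $\Gamma$-invariant.
\end{proof}

\begin{prop}[Transfer]\label{transfer}
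Let $b,b'\in B(\OO)$ and $\sigma\in\Gamma$ with $\sigma\bar b=\bar b'$. Let $\vp_i$ be potentials on $X_{b_i}$ such that $I(\vp_i)$ and $\cM(\vp_i)$ are bounded above by $O(R_i)$. For every $\e>0$ there are potentials $\vp'_i$ on $X_{b'_i}$, with $I(\vp'_i)=O(R_i)$, which have the following properties.
\begin{enumerate}
\item $\lim\cM(\vp_i')/R_i\le\lim\cM(\vp_i)/R_i+\e$.
\item Let $u$ be the potential of an algebraic metric over some $P\to B$. If $p,p'\in P(\OO)$ lie over $b,b'$ and $\sigma\bar p=\bar p'$, then
\[
\lim\frac{I(\vp_i,u_{p_i})}{R_i}\le C_n\lim\frac{I(\vp'_i,u_{p'_i})}{R_i}+\e .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use Proposition \ref{approx} with $R=\Lambda R_i$, where $\Lambda$ is large, and with an accuracy much smaller than $\min\{1,\e\}/\Lambda$. Part (1) gives $\gamma\in\GL_{N_m}(\OO)$. Let $\gamma'$ be a lift of $\sigma\bar\gamma$. Put $\psi_i=\FS_m(\gamma_i)$ on $X_{b_i}$, and $\psi_i'=\FS_m(\gamma_i')$ on $X_{b_i'}$. By Lemmas \ref{deligne} and \ref{Mbeta}, the differences
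\[
\cM^\beta(\psi_i)-\cM^\beta(\psi_i'),\qquad I(\psi_i)-I(\psi_i'),\qquad I(\psi_i,u_{p_i})-I(\psi'_i,u_{p'_i})
\]
are all $o(R_i)$. So part (2) applies to $\psi_i'$ and gives $\vp_i'$. The first property is immediate. The second follows from the quasi-triangle inequality.
\end{proof}

\section{Constructibility}\label{s4}

We recall a standard consequence of the implicit function theorem \cite{FS,LS}.

\begin{lem}\label{ift}
Suppose that $B$ is smooth and that the group scheme $\cA=\Aut(\cX,\cL)$ is smooth over $B$. Then a cscK metric on one fibre extends to a smooth family of cscK metrics on the nearby fibres.
\end{lem}

Indeed, near a reductive fibre the identity component of $\cA$ is reductive, and hence locally constant. So a maximal compact subgroup acts on all nearby fibres. The equivariant implicit function theorem gives extremal metrics on them. These are cscK, because the Futaki invariant of the action is constant.

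\begin{theo}\label{generic}
Suppose that $B$ is irreducible and that the cscK fibres are Zariski dense in $B$. There are a non-empty affine open set $B^\circ\subset B$ and $\delta,C>0$ such that, for all $b\in B^\circ$, the K-energy is $\Aut(X_b,L_b)$-invariant and
\begin{equation}\label{gencoer}
\cM\ge\delta I_{\Aut}-C\ell_{B^\circ}(b).
\end{equation}
In particular, each such fibre has a cscK potential $\vp$ with $I(\vp),\cM(\vp)\le C'\ell_{B^\circ}(b)$.
\end{theo}

\begin{proof}
Shrink $B$ so that Lemma \ref{ift} applies. The cscK locus is then non-empty and open in the classical topology. The differential of the character of $\cA$ on $\lambda$ is an algebraic section of a vector bundle on $B$. It vanishes on this locus, and so everywhere. Thus $\cM$ is invariant on every fibre.

Choose a cscK point $b_0$ which lies on no proper subvariety defined over $k_0$. By Theorem \ref{known}, we have $\cM\ge\delta_0I_{\Aut}-C_0$ on $X_{b_0}$. Put $\delta=\delta_0/(2C_n)$, with $C_n$ as in Proposition \ref{transfer}.

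Enumerate the non-zero elements $f_1,f_2,\dots$ of $k_0[B]$, and let $\ell_i=\ell+\sum_{j\le i}\big|\log|f_j|\big|$. Suppose that \eqref{gencoer} fails, for every $C$, on each of the sets $\{f_1\cdots f_i\ne0\}$. Then there are points $b_i$ and potentials $\vp_i$ on $X_{b_i}$ with
\[
\cM(\vp_i)<\delta I_{\Aut}(\vp_i)-i\,\ell_i(b_i).
\]
Applying automorphisms, we may assume that $R_i:=I(\vp_i)\le I_{\Aut}(\vp_i)+1$. Since $\cM(\vp_i)\ge-C(R_i+\ell(b_i))$, we have $\ell_i(b_i)=o(R_i)$. So $(R_i)$ is a scale, $b\in B(\OO)$, and $|f_j(\bar b)|=1$ for all $j$.

Thus $\bar b$ and $b_0$ both embed $k_0(B)$ in $\K$ as a trivially valued subfield. By Lemma \ref{field}, there is $\sigma\in\Gamma$ with $\sigma\bar b=b_0$. Apply Proposition \ref{transfer} with the constant sequence $b_i'=b_0$. We obtain potentials $\vp_i'$ on $X_{b_0}$ with $\lim\cM(\vp_i')/R_i\le\delta+\e$. By coercivity there are $a_i'\in\cA_{b_0}$ with
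\[
\lim I(\vp_i',u_{a_i'})/R_i\le(\delta+\e)/\delta_0 .
\]

In particular $I(u_{a_i'})=O(R_i)$. Apply the first estimate of Lemma \ref{skoda} to both $h_{b_0}$ and its pull-back by $a_i'$. It shows that the oscillation of $u_{a_i'}$ is at most $I(u_{a_i'})+C$. After multiplication by scalars, $a_i'$ and its inverse therefore act on $H^0(X_{b_0},L_{b_0})$ with norm $e^{O(R_i)}$. That is, $a'\in\cA(\OO)$.

Since $\cA$ is smooth over $B$, the point $\sigma^{-1}\bar a'$ lifts to a sequence $a_i\in\cA_{b_i}$. Then
\[
1=\lim\frac{I_{\Aut}(\vp_i)}{R_i}\le\lim\frac{I(\vp_i,u_{a_i})}{R_i}\le C_n\frac{\delta+\e}{\delta_0}+\e .
\]
This is false for small $\e$, which proves \eqref{gencoer}. The last assertion follows from Theorem \ref{known} and $\cM(0)\le C\ell$.
\end{proof}

\begin{cor}\label{constr}
The cscK locus of any family is constructible.
\end{cor}

\begin{proof}
Whenever the locus is dense in an irreducible closed subset, it contains a non-empty open part of that subset. Noetherian induction gives the result.
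\end{proof}

\section{The moduli space}\label{s5}

\subsection{The Calabi flow and orbit closures}

Fix the Hilbert polynomial. By Matsusaka's theorem, there is $k$ such that $L^j$ is very ample and has no higher cohomology for all $j\ge k$. Let $H$ be the quasi-projective scheme of polarized manifolds equipped with bases of $H^0(L^k)$ and $H^0(L^{k+1})$. The stack of polarized manifolds is $[H/G]$, where $G$ is a product of two general linear groups. The elements $(t^k,t^{k+1})$ act trivially on $H$, and we call them \emph{scalars}. Let $G_c\subset G$ be the product of the unitary groups.

We say that $x\in H$ is \emph{unitary} for a positively curved metric $h$ on $L_x$ if its bases are $L^2$-orthonormal. A triple $(X,L,h)$ determines one $G_c$-orbit of unitary points. Theorem \ref{known}(3) and the Matsushima--Lichnerowicz theorem give the following.
\begin{enumerate}
\item[(U)] If two points of one $G$-orbit are unitary for cscK metrics, they lie in one $G_c$-orbit. The stabilizer of such a point is the Zariski closure of its intersection with $G_c$.
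\end{enumerate}

We use the stability theorem for the Calabi flow.

\begin{theo}[Chen--Sun {\cite[Section 5]{CS}}]
Let $J_0$ be a cscK complex structure compatible with a symplectic form $\omega$. Fix a $C^r$ neighbourhood of $J_0$, with $r$ large. If a compatible integrable $J$ is sufficiently close to $J_0$, then the Calabi flow starting at $J$ exists for all time. In the gauge where $\omega$ is fixed, it stays in the given neighbourhood and converges to a cscK structure.
\end{theo}

In terms of $H$ this reads as follows. Convergence of pairs $(x,h)$ means convergence of the points together with $C^2$ convergence of the metrics on the embedded manifolds. Neighbourhoods are classical unless we say otherwise.

\begin{cor}\label{flow}
Let $x_0$ be unitary for a cscK metric $h_0$, and let $N$ be a compact $G_c$-invariant neighbourhood of $x_0$. For $x$ sufficiently close to $x_0$ there are a Calabi flow $h(t)$ on $L_x$, of uniformly bounded geometry, and a path $g_t\in G$ with $g_0=1$, such that:
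\begin{enumerate}
\item $g_tx\in N$ for all $t$, and $g_tx$ is unitary for $h(t)$ when $t\ge1$;
\item $(g_tx,h(t))$ converges to a unitary cscK pair $(x_\infty,h_\infty)$;
\item $(x_\infty,h_\infty)\to(x_0,h_0)$ modulo $G_c$ as $x\to x_0$.
\end{enumerate}
\end{cor}

\begin{proof}
Extend $h_0$ smoothly to the nearby fibres. By Moser's lemma, they become complex structures on a fixed symplectic manifold, carrying a fixed Hermitian line bundle with a connection close to the original one. The isotopy which fixes $\omega$ along the Calabi flow lifts to the line bundle and fixes this connection. The spaces of holomorphic sections have constant dimension, so they depend continuously on the complex structure and the connection. Choose orthonormal bases continuously, and join the initial one to the nearby basis given by $x$.
\end{proof}

\begin{lem}\label{sep}
\begin{enumerate}
\item Suppose that two flows as in Corollary \ref{flow} live on the same polarized manifold, with unitary points $g_tx$ and $g_t'x$. Then $g_t'g_t^{-1}$ is bounded modulo scalars.
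\item If $x_j\to x$ and $g_jx_j\to x'$, where $x$ and $x'$ are cscK, then $x'\in Gx$.
\end{enumerate}
\end{lem}

\begin{proof}
The Calabi flow does not increase the Mabuchi distance \cite{CaCh,BDL1}. So the relative potential of the two flows is bounded in $L^1$ for both volume forms. By bounded geometry, the Green function of one metric bounds this potential from above, and that of the other bounds it from below. Hence the two sup norms on sections are uniformly equivalent. Each is uniformly equivalent to the corresponding $L^2$ norm, which gives (1).

For (2) we may assume that $x$ and $x'$ are unitary. Run the flows from $x_j$ and from $g_jx_j$. By (1) their limits lie in one $G$-orbit, and so by (U) in one $G_c$-orbit. Let $j\to\infty$.
\end{proof}

Let $U\subset H$ be the set of points whose orbit closure contains a cscK point. These are the analytically semistable points.

\begin{proof}[Proof of Theorem \ref{main1}]
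The first assertion is Corollary \ref{constr}. The relation $y\in\overline{Gx}$ is constructible, so $U$ is constructible. By Corollary \ref{flow}, $U$ is open in the classical topology. Hence it is Zariski open. Finally, every family is Zariski locally pulled back from $H$.
\end{proof}

By Lemma \ref{sep}(2), the closure of an orbit in $U$ contains exactly one cscK orbit. We call the set of all points which degenerate to a given cscK orbit a \emph{class}. It follows that the closed orbits in $U$ are exactly the cscK orbits.

\subsection{Charts and gluing}

Let $x_0$ be a unitary cscK point. Its stabilizer is reductive. By the slice theorem of \cite{AHR}, there are an affine $G$-scheme $W$ of finite type and an equivariant \'etale map $f:W\to U$ which maps a closed orbit $Gw_0$ isomorphically onto $Gx_0$, with $f(w_0)=x_0$. Let $q:W\to S=W/\!/G$ be the quotient.

We will use the Kempf--Ness set $\mathcal N\subset W$, that is, the zero set of the moment map for a closed embedding of $W$ in a representation \cite{Sch}. It is real algebraic and proper over $S$. It meets each fibre of $q$ in one $G_c$-orbit, which lies in the closed orbit. In particular, if a neighbourhood of $w_0$ is given, then every orbit over a point close to $q(w_0)$ meets it.

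\begin{lem}\label{chart}
After replacing $S$ by an affine Zariski neighbourhood of $q(w_0)$, the following holds. The map $f$ sends each fibre of $q$ bijectively onto a class. Each point of $S$ has a neighbourhood $\Omega$ such that $f$ is injective on $q^{-1}(\Omega)$.
\end{lem}

\begin{proof}
Choose a $G_c$-invariant open neighbourhood $\widetilde N$ of $w_0$ on which $f$ is injective. Apply Corollary \ref{flow} with $N\subset f(\widetilde N)$. Let $\Omega$ be a small neighbourhood of $q(w_0)$.

Every $w\in q^{-1}(\Omega)$ has a translate close to $w_0$. Run the flow from its image in $U$. By uniqueness of path lifting, we obtain $g_t\in G$ with $g_tw\to w_\infty\in\widetilde N$, where $f(w_\infty)$ is a unitary cscK point. An element of $G_c$ which fixes $f(w_\infty)$ also fixes $w_\infty$, by injectivity on $\widetilde N$. By (U), the two points have the same stabilizer.

Suppose that $w,w'\in q^{-1}(\Omega)$ and $f(w)=f(w')$. We have $g_tw\to w_\infty$ and $g_t'w'\to w'_\infty$. Scalars act trivially on $W$. So by Lemma \ref{sep} we may assume that $g_t'g_t^{-1}\to g$ along a sequence. Then $gf(w_\infty)=f(w_\infty')$. By (U), we can write $g=g_1g_2$, where $g_1\in G_c$ and $g_2$ fixes $w_\infty$. Injectivity on $\widetilde N$ gives $gw_\infty=w_\infty'$. Hence $g_t'w$ and $g_t'w'$ both tend to $w_\infty'$, and they have the same image under $f$. So $w=w'$, and $f$ is injective on $q^{-1}(\Omega)$.

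The orbit of $w_\infty$ is closed, since $f$ preserves dimensions of orbits and $Gf(w_\infty)$ is closed in $U$. So the fibre of $q$ through $w_\infty$ maps into the class of $f(w_\infty)$. Conversely, let $x$ belong to this class. Translates of $x$ converging to $f(w_\infty)$ lift to points converging to $w_\infty$. By injectivity these lifts lie in one orbit, and hence in the fibre through $w_\infty$. Thus the fibre maps onto the class.

By Corollary \ref{constr} and Chevalley's theorem, the points of $S$ whose fibre maps bijectively onto a class form a constructible set. It contains $\Omega$, so it contains a Zariski neighbourhood of $q(w_0)$. Over any point of that neighbourhood, the closed orbit maps bijectively onto a cscK orbit. The argument above then applies at that point too.
\end{proof}

\begin{prop}\label{gms}
The stack $[U/G]$ has a good moduli space $\bM$, which is a separated algebraic space of finite type. Its closed points are the cscK orbits. The schemes $S$ above are \'etale charts of $\bM$, and a power of $\lambda$ descends to $\bM$.
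\end{prop}

\begin{proof}
Let $f:W\to U$ now be a finite disjoint union of charts which covers $U$. Put $Z=W\times_UW$, an affine scheme. By Lemma \ref{chart}, $f$ maps each fibre of $q$ homeomorphically onto a class. Hence each non-empty fibre of $Z\to S\times S$ is equivariantly homeomorphic to a class. So both projections $Z\to W$ are \'etale and map closed orbits bijectively onto closed orbits.

By Luna's fundamental lemma, these projections are pulled back from \'etale maps $Z/\!/G\to S$. The map $Z/\!/G\to S\times S$ is unramified and injective, so it is an \'etale equivalence relation. Its quotient $\bM$ is a good moduli space by \'etale descent, as in \cite{AFS}.

For separatedness we show that $Z/\!/G\to S\times S$ is proper in the classical topology. Suppose that $(y_j,y_j')\in Z/\!/G$ converges to $(y,y')$ in $S\times S$. Lift both sequences to $\mathcal N$ and pass to a subsequence. Lemma \ref{sep}(2) shows that $(y,y')\in Z/\!/G$. Since the first projection is \'etale, there are points $(y_j,y_j'')$ converging to $(y,y')$ in $Z/\!/G$. The local injectivity in Lemma \ref{chart} forces $y_j''=y_j'$ for large $j$.

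Finally, the stabilizers of cscK points act on $\lambda$ by characters of finite order. The orders are bounded, because the stabilizers have boundedly many components. So a power of $\lambda$ descends \cite[Theorem 10.3]{Alp}.
\end{proof}

\section{The metric on the CM line bundle}\label{s6}

In this section $q:W\to S$ is a chart, with its reduced structure, on which a power of $\lambda$ has an invariant frame. We apply Sections \ref{s2}--\ref{s4} to a power of the polarization over $B=W$, with all data defined over $k_0$.

Let $\tM(w,h)$ be the weight of the Deligne norm $\|\cdot\|_h$ in the frame, divided by a positive constant so that
\[
\tM(w,h_we^{-\vp})=\cM(\vp)+\nu(w).
\]
The function $\nu$ is continuous, and it is invariant by Lemma \ref{deligne}. The function $\tM$ is unchanged when $G$ acts on pairs $(w,h)$. For $g\in G$, we write $g^*h_{gw}$ for the reference metric of $gw$, viewed on $L_w$. This is an algebraic metric over $G\times W$.

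\subsection{Positivity}

\begin{prop}\label{positive}
The number $\Phi=\inf_h\tM(w,h)$ depends only on $q(w)$, and defines a continuous function on $S$. Every irreducible subvariety of $S$ has a dense Zariski open subset on which $\Phi$ is smooth and strictly plurisubharmonic.
\end{prop}

\begin{proof}
Along the Calabi flow the K-energy converges to its infimum \cite{Str,BDL1}. With the notation of Corollary \ref{flow} and Lemma \ref{chart}, we get
\[
\inf_h\tM(w,h)=\tM(w_\infty,h_\infty)=\inf_h\tM(w_\infty,h).
\]
So the infimum depends only on $q(w)$. It is continuous by Corollary \ref{flow}(3).

Given an irreducible subvariety of $S$, Corollary \ref{constr} provides a smooth locally closed $B\subset W$ which consists of cscK points and is \'etale over a dense open part of the subvariety. After shrinking $B$, Lemma \ref{ift} applies. The image of $G\times B$ has dimension $\dim B$ plus the dimension of an orbit. So we may also assume that the tangent spaces of $B$ meet those of the orbits trivially. This says that the Kodaira--Spencer map of the pairs $(X_b,L_b)$ is injective.

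Locally on $B$, choose a smooth family of cscK metrics on $\cL$. Let $\omega$ be its curvature on the total space, and let $\Theta$ be the induced curvature of $K_{\cX/B}$. Up to a positive factor,
\[
dd^c\Phi=\int_{\cX/B}\Big(\Theta\wedge\omega^n+\frac{\underline s}{n+1}\omega^{n+1}\Big).
\]
Let $v$ be the $\omega$-horizontal lift of a tangent vector of $B$, and put $\zeta=\omega(v,\bar v)$. With the usual normalizations, $\Theta(v,\bar v)=|\bar\partial v|^2+\Delta\zeta$ on the fibre, and the trace of $\Theta$ on the fibre is $-\underline s$. So the terms involving $\zeta$ drop out, and the integral is a positive multiple of $\int_{X_b}|\bar\partial v|^2\omega^n$. This is the Weil--Petersson form (cf.\ \cite{FS,DN}).

The Kodaira--Spencer class of the pair is represented by $(\bar\partial v,\iota_v\omega|_{X_b})=(\bar\partial v,0)$. Hence the form is positive definite.
\end{proof}

The functions $\Phi$ are, up to a constant factor, the weights of a continuous metric on the descended CM line bundle, namely $\sup_h\|\cdot\|_h$. We need to understand it at infinity.

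\subsection{Coercivity where the automorphism group jumps}

\begin{lem}\label{local}
Every $y_0\in S$ has a neighbourhood $\Omega$ with the following property, for some compact set $N\subset W$ and some $C>0$. For every $w\in q^{-1}(\Omega)$ and every positively curved metric $h$ on $L_w$, there is $g\in G$ with
\[
gw\in N,\qquad I(h,g^*h_{gw})\le C\big(\tM(w,h)-\Phi(q(w))+1\big).
\]
\end{lem}

\begin{proof}
Take $\Omega$ small and compact. By Corollary \ref{flow}, Lemma \ref{chart} and uniqueness, there are a compact set $N$ and a constant $C_1$ such that:
\begin{enumerate}
\item[($*$)] for every cscK pair $(w,h)$ over $\Omega$, there is $g$ with $gw$ in the interior of $N$ and $I(h,g^*h_{gw})<C_1$.
\end{enumerate}
For $w$ over $\Omega$ and $h\in\cE^1$, put $F(h)=\tM(w,h)-\Phi(q(w))\ge0$. Let $\rho(h)$ be the $d_1$-distance from $h$ to the set of metrics $g^*h_{gw}$ with $gw\in N$. This set is invariant under scaling. By Lemma \ref{skoda}, $1+\rho(h)$ is uniformly comparable with $1+\inf_{gw\in N}I(h,g^*h_{gw})$.

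\emph{Step 1. For every sufficiently large $t$ there is $\e_0>0$ such that $\rho(h)=t$ implies $F(h)>\e_0$.}

Suppose not. By Theorem \ref{known}(1), there are smooth pairs $(w_j,h_j)$ over $\Omega$ with $\rho(h_j)\to t$ and $F(h_j)\to0$. Acting by $G$, we may assume that $w_j\in N$, that $w_j\to w$, and that $I(h_j,h_{w_j})\le Ct$.

Fix $R\gg t$. For each integer $p\ge1$, apply Proposition \ref{approx}(1) with $\e R=1/p$. The resulting matrices $\gamma_{j,p}$ are bounded in $j$. Along a diagonal subsequence they converge to matrices $\gamma_p$. Now use the lower semicontinuity of $\cM^\beta$, the continuity of $\Phi$, and Proposition \ref{approx}(2). We obtain metrics $h^{(p)}$ on $L_w$ with
\[
I(h^{(p)},\FS(\gamma_p))\le1/p,\qquad F(h^{(p)})\le2/p .
\]
After scaling they are $d_1$-bounded. By Theorem \ref{known}, a subsequence converges to a minimizer, which is a smooth cscK metric $h$.

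Take $g$ as in ($*$) for $(w,h)$, and fix $p$ with $I(h^{(p)},h)\le1$. For large $j$ we have $gw_j\in N$. Moreover $I(\FS(\gamma_{j,p}),g^*h_{gw_j})$ converges to $I(\FS(\gamma_p),g^*h_{gw})$. The quasi-triangle inequality gives
\[
I(h_j,g^*h_{gw_j})\le C_n(C_1+1).
\]
This bounds $\rho(h_j)$ independently of $t$, which is a contradiction for large $t$.

\emph{Step 2.} The closure of $Gw$ contains a cscK pair as in ($*$). Extending its metric to nearby fibres, we find metrics on $L_w$ with $F$ arbitrarily small and $\rho$ uniformly bounded. Take $t$ larger than this bound. The set $\{F\le\e_0\}$ is geodesically convex, hence connected. By Step 1, $\rho<t$ on all of it.

By compactness and the continuity of $\Phi$, there is $C_2$ such that $h_w$ is within distance $C_2$ of $\Sigma=\{F\le\e_0/2\}$ for every $w\in N$ over $\Omega$. Hence, for every $w$ over $\Omega$, the set $\{F\le\e_0\}$ lies within distance $t+C_2$ of $\Sigma$.

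Let $t'=t+C_2+2$, and suppose that $d_1(h,\Sigma)>t'$. Take a geodesic to $h$ from a point of $\Sigma$ which is nearest to $h$ up to an error of one. At distance $t'$ along it we have $F>\e_0$. By convexity, $F(h)\ge\e_0d_1(h,\Sigma)/(2t')$. Since $\rho(h)\le t+d_1(h,\Sigma)$, the lemma follows.
\end{proof}

\subsection{Behaviour at infinity}

The map $q:\mathcal N\to S$ is proper, surjective and semialgebraic. By \eqref{loj},
\begin{equation}\label{KN}
\ell_W(w)\le C\ell_S(q(w))\qquad\text{for }w\in\mathcal N.
\end{equation}
Testing with the reference metric at such a point gives $\Phi\le C\ell_S$.

\begin{theo}\label{growth}
For every $y\in S$ there are $w\in q^{-1}(y)$ and a cscK potential $\vp$ on $X_w$ with
\[
\ell_W(w)+I(\vp)\le C\ell_S(y).
\]
\end{theo}

\begin{proof}
Let $r(y)$ be the infimum of $\ell_W(w)+I(\vp)$ over all such pairs. Suppose that $R_i=r(y_i)$ satisfies $\ell_S(y_i)=o(R_i)$. Choose cscK pairs $(w_i,\vp_i)$ over $y_i$ with $\ell(w_i)+I(\vp_i)\le2R_i$. Then $w\in W(\OO)$, and
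\[
\tM(w_i,\vp_i)=\Phi(y_i)\le o(R_i).
\]

The coordinates of $\bar y\in S(\K)$ have absolute value at most one. Using a coefficient field which contains $k_0$, we find $y^\flat\in S(\K)$ such that $|\bar y-y^\flat|<1$ and $k_0(y^\flat)$ is trivially valued. This field embeds in $\C$ over $k_0$. By Lemma \ref{field}, some $\sigma\in\Gamma$ sends $y^\flat$ to a point $y_0\in S(\C)$. Let $w'$ be a lift of $\sigma\bar w$. Since $|\sigma\bar y-y_0|<1$, we have $q(w_i')\to y_0$.

Proposition \ref{transfer} and the invariance of $\nu$ give potentials $\vp_i'$ with $\lim\tM(w_i',\vp_i')/R_i\le\e$. By Lemma \ref{local} at $y_0$, there are $g_i'\in G$ with
\[
g_i'w_i'\in N,\qquad\lim I\big(\vp_i',g_i'^*h_{g_i'w_i'}\big)/R_i\le C\e .
\]
Here $C$ does not depend on $\e$.

In particular $I(h_{w_i'},g_i'^*h_{g_i'w_i'})=O(R_i)$. By Lemma \ref{skoda}, applied at $w_i'$ and at $g_i'w_i'$, the relative potential of these two metrics has oscillation $O(R_i)$. By \eqref{loj}, each of the two sets of bases is orthonormal, up to a factor $e^{O(R_i)}$, for the corresponding sup norm. So $g'\in G(\OO)$ after multiplication by scalars.

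Let $g\in G(\OO)$ be a lift of $\sigma^{-1}\bar g'$. By the invariance of $\ell$ and by Proposition \ref{transfer}(2),
\[
\ell(g_iw_i)=o(R_i),\qquad\lim I\big(\vp_i,g_i^*h_{g_iw_i}\big)/R_i\le C'\e .
\]
For small $\e$ this contradicts the definition of $R_i=r(y_i)$.
\end{proof}

\begin{theo}\label{tame}
The function $\Phi$ is tame on $S$.
\end{theo}

\begin{proof}
Theorem \ref{growth} and Lemma \ref{holder} give $\Phi\ge-C\ell_S$. Hence $|\Phi|\le C\ell_S$.

Proposition \ref{transfer} with $\sigma=1$ has the following consequence.
\begin{enumerate}
\item[($**$)] Let $w,w'\in W(\OO)$ with $\bar w=\bar w'$. If the $X_{w_i}$ have cscK potentials with $I=O(R_i)$, then $\Phi(q(w_i'))\le\Phi(q(w_i))+o(R_i)$.
\end{enumerate}
Fix a point of $S(\K)$, and let $S_0$ be its Zariski closure over $\C$. Fix one lift $z\in S_0(\OO)$, and let $y\in S(\OO)$ be any lift. We must show that $\Phi(y_i)-\Phi(z_i)=o(R_i)$.

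Given $w\in W(\OO)$ over $y$, let $Y$ be the Zariski closure of $\bar w$ over $\C$. The map $Y\to S_0$ is dominant, so it is smooth at the generic point $\bar w$. By Lemma \ref{field}, there is $w'\in Y(\OO)$ over $z$ with $\bar w'=\bar w$. We use this construction twice.

First choose $w$ by Theorem \ref{growth}. Then ($**$) gives $\Phi(z_i)\le\Phi(y_i)+o(R_i)$.

Next choose $w_i\in\mathcal N$, which is allowed by \eqref{KN}. The real sequences form a real closed subfield of $\K$ of index two, and $\bar w$ satisfies the equations of $\mathcal N$ over this subfield. The set $\mathcal N$ is contained in the cscK locus, which is constructible. By the Tarski--Seidenberg principle, $\bar w$ is a $\K$-point of that locus. Hence the cscK points are dense in $Y$.

Let $Y^\circ$ be given by Theorem \ref{generic}. Since $\bar w'$ is the generic point of $Y$, we have $w'\in Y^\circ(\OO)$. So the $X_{w_i'}$ have cscK potentials with $I=O(R_i)$. Now ($**$), with $w$ and $w'$ exchanged, gives $\Phi(y_i)\le\Phi(z_i)+o(R_i)$.
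\end{proof}

\section{An ampleness criterion}\label{s7}

We call a metric on a line bundle over an algebraic space \emph{tame} if its weights are tame on some finite \'etale cover by affine trivializing charts.

\begin{theo}\label{ample}
Let $M$ be a separated algebraic space of finite type over $\C$, and let $\lambda$ be a line bundle on $M$ with a continuous tame metric $\|\cdot\|$. Suppose that every irreducible subvariety has a dense Zariski open subset on which the metric is smooth with positive curvature. Then $M$ is a quasi-projective scheme and $\lambda$ is ample.
\end{theo}

We need the theorem of Zariski and Fujita \cite{Fuj}. We recall the proof, since it is used for algebraic spaces.

\begin{lem}\label{ZF}
Let $t_1,\dots,t_r$ be sections of a line bundle $N$ on a proper algebraic space, with common zero scheme $T$. If $N|_T$ is ample, then for large $m$ all sections of $N^m|_T$ extend. In particular $N^m$ is globally generated.
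\end{lem}

\begin{proof}
For a coherent sheaf $F$, we claim that $H_*(F)=\bigoplus_{m\ge0}H^1(F\otimes N^m)$ is a finite module over the polynomial ring in the $t_j$. We use induction on the support. If the support lies in $T$, Serre vanishing applies. Otherwise choose $t_j$ which does not vanish identically on the support. Dividing by the $t_j$-power torsion, we may assume that $t_j$ is injective on $F$. In positive degrees, $H_*(F)/t_jH_*(F)$ embeds in $H_*(F/t_jF)$, and the claim follows.

The image of the coboundary $\bigoplus H^0(T,N^m)\to H_*(\mathcal I_T)$ is thus a finite module which is killed by all $t_j$. So it vanishes in large degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ample}]
Being a scheme and ampleness can both be checked on the reduction, so we assume that $M$ is reduced. Choose a compactification $\overline M$ \cite{CLO} whose boundary $\partial$ is a Cartier divisor, and on which $\lambda$ extends to a line bundle $\bar\lambda$. Choose continuous metrics on $\cO(\partial)$ and on $\bar\lambda$. Write $\ell=-\log|s_\partial|^2\ge1$ and $\|\cdot\|^2=|\cdot|^2e^{-\Phi}$.

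By the valuative criterion, the sequences with $\ell(y_i)=O(R_i)$ are the points of $M(\OO)$. Since $\OO$ is strictly henselian, two such points with the same reduction lift to one chart, again with the same reduction. So $\ell$ and $\Phi$ are tame functions on $M$: they are $O(\ell)$, and their limits depend only on the reduction. The same holds on any other compactification, for any extension of a power of $\lambda$.

Let $Y\subset M$ be a reduced closed subspace. Call $s\in H^0(Y,\lambda^k)$ \emph{small} if $\|s\|^2\le Ce^{-\delta\ell}$ for some $\delta>0$. Every algebraic section has norm at most $e^{C\ell}$. So it becomes small after multiplication by a high power of a small section. We prove the following statement by noetherian induction on $Y$.
\begin{quote}
\emph{For some $k$, finitely many small sections generate $\lambda^k|_Y$ and define a quasi-finite morphism to projective space.}
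\end{quote}
For $Y=M$ this proves the theorem, by Zariski's main theorem.

\emph{Step 1. One small section.} Let $Y^\circ\subset Y$ be a smooth, dense, affine open set on which the metric is smooth and positively curved. Let $\pi:Y'\to\overline Y$ be a resolution by a projective manifold, possibly disconnected. Shrinking $Y^\circ$, we may assume that $\pi$ is an isomorphism over it.

The weights are continuous on $\pi^{-1}Y$ and psh on a dense Zariski open set, so they are psh. After twisting $\bar\lambda$ by a multiple of $\partial$, we have $\Phi\le0$. The metric then extends to a semipositive singular metric on $\pi^*\bar\lambda$. It has positive non-pluripolar mass on each component of $Y'$.

For every $\e>0$ there is $N_\e$ such that $\Phi$ varies by at most $\e\ell(y)+N_\e$ on the ball of radius $e^{-N_\e\ell(y)}$ about any $y\in\pi^{-1}Y$. Otherwise a sequence of counterexamples, with the scale $R_i=\ell(y_i)$, would contradict tameness. Let $u$ be a holomorphic section of $\lambda^k$, possibly twisted by a fixed Hermitian line bundle on $Y'$. The mean value inequality on this ball gives
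\begin{equation}\label{mean}
\|u(y)\|^2\le C_{k,\e}\,e^{(k\e+C_\e)\ell(y)}\int_{\rm ball}\|u\|^2dV,
\end{equation}
where $C_\e$ does not depend on $k$.

A psh weight of positive mass dominates the weight of a K\"ahler current \cite[Proposition 3.6]{DX}. Let $\Psi\le\Phi$ be such a weight. Let $\Delta\ge\pi^*\partial$ be an effective divisor whose support contains $Y'\setminus Y^\circ$. For small $\delta>0$, the weight $\Psi+\delta\log|s_\Delta|^2$ still defines a K\"ahler current. For large $k$, H\"ormander's estimate gives a section $s$ of $\pi^*\bar\lambda^k$, non-zero on each component, with
\[
\int_{Y'}\|s\|^2|s_\Delta|^{-2k\delta}dV<\infty .
\]
Over $Y$, the section $s$ vanishes along $\Delta$ to order at least $k\delta-1$. For large $k$ it therefore descends to $Y$ and vanishes on $Y\setminus Y^\circ$. By \eqref{mean} with $\e<\delta$, it is small for large $k$.

Normalize $s$ so that $\|s\|^2\le e^{-\delta_s\ell}$. Let $Z=\{s=0\}$, with the reduced structure. Then $Y\setminus Z$ is affine. If $Z$ is empty we are done, so assume that it is not.

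\emph{Step 2. For every $\e>0$ there are small sections $t_1,\dots,t_r$ of some $\lambda^{k'}$ on $Y$, vanishing on $Z$, with}
\begin{equation}\label{lower}
\frac1{k'}\log\sum\|t_j\|^2\ge2\e\big(\log\|s\|^2-\ell\big)-C .
\end{equation}

Fix a sufficiently ample Hermitian line bundle $A$ on $Y'$. Let $u_j$ be an orthonormal basis of the sections of $\pi^*\bar\lambda^k\otimes A$ which are $L^2$ for our metric. By the Ohsawa--Takegoshi theorem and \eqref{mean}, for any $\e'>0$,
\[
C^{-1}\le\sum\|u_j\|^2\le C_{k,\e'}\,e^{(k\e'+C_{\e'})\ell}\qquad\text{on }\pi^{-1}Y .
\]
Choose sections $a_l$ which generate $A^{-1}$ on the affine variety $Y\setminus Z$. Let the $t$'s be the products $s^pa_lu_j$, where $p=\lfloor\e k\rfloor$. For large $k$ they are regular on $\pi^{-1}Y$, descend to $Y$, and vanish on $Z$. They are small if $\e'<\e\delta_s/2$ and $k$ is large. There is $p_1$, independent of $k$, with $\sum|a_l|^2\ge C^{-1}\|s\|^{2p_1}e^{-p_1\ell}$. This gives \eqref{lower} for large $k$.

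\emph{Step 3. There are a compactification $Y_1$ of $Y$ dominating $\overline Y$, and an extension $N_1$ of some $\lambda^k$, such that $N_1$ is ample on the closure $Z_1$ of $Z$ and}
\begin{equation}\label{psi}
\psi:=\frac1k\log\frac{\|\cdot\|^2}{|\cdot|_1^2}\le-\delta\ell+C\qquad\text{on }Y .
\end{equation}
\emph{Here $|\cdot|_1$ is a continuous metric on $N_1$, and $\delta>0$.}

By induction, $\lambda|_Z$ is ample and a power of it is generated by small sections. Let $Z^*$ be a projective compactification of $Z$ which dominates $\overline Z$. Multiply the homogeneous coordinates of $Z^*$ by generators of $\lambda^a\otimes\cO_{Z^*}(-1)$ on $Z$, for large $a$, and then by high powers of generating small sections. We obtain small sections $\sigma_j$ which generate some $\lambda^k|_Z$ and embed $Z$, such that the closure of the image dominates $\overline Z$.

Twist $\bar\lambda$ further by $\partial$, so that the $\sigma_j$ extend to $\overline Z$. Let $\mathfrak a\subset\cO_{\overline Y}$ be the preimage of their base ideal. It is cosupported on the boundary. On the blow-up of $\mathfrak a$, the line bundle $N_0=\bar\lambda^k\otimes\mathfrak a$ is ample on the closure of $Z$. Define $\psi_0$ from $N_0$ as in \eqref{psi}. On $Z$ we have
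\[
\psi_0=\frac1k\log\sum\|\sigma_j\|^2+O(1)\le-2\delta\ell+C .
\]

Let $|\mathcal I_Z|^2$ be the sum of squares of local generators of the ideal of $\overline Z$, patched by a partition of unity. We claim that there is $N$ such that $\psi_0\le-\delta\ell+N$ wherever $|\mathcal I_Z|^2\le e^{-N\ell}$. Otherwise a sequence of counterexamples, with the scale $R_i=\ell(y_i)$, would reduce to a point of $Z(\K)$. This point also lifts to $Z(\OO)$, which contradicts the tameness of $\psi_0$.

Now blow up $\mathcal I_{\overline Z}+\cO(-N'\partial)$, with $N'\gg N$, to obtain $Y_1$. This ideal becomes $\cO(-F)$, where $N'\partial-F$ is effective and disjoint from $Z_1$. The closure of $Z$ is unchanged. Put $N_1=N_0\otimes\cO(-k(N'\partial-F))$. Then $N_1$ is ample on $Z_1$, and
\[
\psi=\psi_0-\log\big(1+e^{N'\ell}|\mathcal I_Z|^2\big)+O(1).
\]
Where $|\mathcal I_Z|^2>e^{-N\ell}$, the logarithm is at least $(N'-N)\ell$, while $\psi_0\le C\ell$. So \eqref{psi} holds everywhere.

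\emph{Step 4. Gluing.} On $Y_1\setminus Z_1$, the section $s$ is invertible away from the boundary. So there is $C_1$ such that $\log\|s\|^2+C_1\ell$ is locally bounded below on $Y_1\setminus Z_1$. Take the sections $t_j$ of Step 2 with $2\e(C_1+1)\le\delta$. Passing to powers, we may assume that $k'=k$. By \eqref{lower} and \eqref{psi},
\begin{equation}\label{away}
\sum|t_j|_1^2\quad\text{is locally bounded away from zero on }Y_1\setminus Z_1 .
\end{equation}

The $t_j$ embed $Y$ in the total space of $N_1^{\oplus r}$. Let $Y_2$ be the closure of $Y$ in the projective completion of this bundle over $Y_1$. Let $N_2$ be the pull-back of $N_1$, twisted by the divisor at infinity. The $t_j$ extend to sections of $N_2$. Their common zero scheme $T$ is the intersection of $Y_2$ with the zero section. It contains $Z$, and by \eqref{away} it is supported in $Z_1$. Hence $N_2|_T=N_1|_T$ is ample.

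By Lemma \ref{ZF}, for large $m$ the sections of $N_2^m$ generate $\lambda^{km}|_Y$ and separate the points of $Z$. Every such section $t$ satisfies
\[
\|t\|^2\le C\Big(e^{k\psi}+\sum\|t_j\|^2\Big)^m,
\]
so it is small. Take $m$ large and divisible, and add the small sections $s^a$ and $s^af_j$ of the same degree, where the $f_j$ generate the coordinate ring of $Y\setminus Z$. The resulting morphism is injective on $Z$ and on $Y\setminus Z$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and Corollary \ref{volume}]
The stack is $[U/G]$, and Proposition \ref{gms} gives its good moduli space $\bM$. By Proposition \ref{positive} and Theorem \ref{tame}, the descended CM line bundle satisfies the hypotheses of Theorem \ref{ample}. This proves Theorem \ref{main2}.

In Step 1 above we saw that the Weil--Petersson form of a subvariety extends to a closed positive current on a projective resolution of its closure. The volume is the non-pluripolar mass of this current, which is finite.
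\end{proof}

\end{document}
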